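\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pa}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\vs}{\varsigma}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title[Separation with heat transfer]{Separation for the steady Prandtl system with heat transfer: Stewartson's conjecture and Buckmaster's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine what becomes of Goldstein's square-root singularity in a steady compressible boundary layer that exchanges heat with the wall, in the classical model with Prandtl number one. On a heated wall the singularity disappears: for all monotone inflow data, the wall shear is differentiable at the separation point. This proves, for the wall shear on heated walls, a conjecture made by Stewartson in 1962. On a cooled wall, the shear of a layer that stays monotone near the wall either obeys Buckmaster's law $c\sqrt{X^*-x}\,|\log(X^*-x)|$, with an explicit constant, or vanishes faster than the square root. Buckmaster's law holds after every sufficiently weak cooling of a monotone flow with constant pressure gradient and a Goldstein singularity.
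\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the 2-D steady Prandtl system with heat transfer
\begin{equation}\label{P}
\left\{
\begin{aligned}
&u\pa_xu+v\pa_yu-\pa_y^2u+\beta(x)T=0,\qquad x\ge0,\ y\ge0,\\
&u\pa_xT+v\pa_yT-\pa_y^2T=0,\qquad \pa_xu+\pa_yv=0,\\
&(u,v,T)|_{y=0}=(0,0,1),\qquad \lim_{y\to\infty}(u,T)=(U(x),T_\infty),
\end{aligned}
\right.
\end{equation}
where $T_\infty>0$ is a constant and $UU'+\beta T_\infty=0$. This is the compressible boundary layer on an isothermal wall, for a gas with Prandtl number one and viscosity proportional to temperature, after the Illingworth--Stewartson transformation \cite{S49,CR}. The unknown $T$ is the total enthalpy divided by its wall value. The wall is \emph{heated} if $T_\infty<1$ and \emph{cooled} if $T_\infty>1$. For $T\equiv1$ one recovers the incompressible Prandtl equation with $p'=\beta$. We assume that $\beta$ and $U$ are smooth and positive on an interval $[0,x_0)$, so the pressure gradient is adverse.

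In the incompressible case, local solutions were constructed by Oleinik \cite{OS}. They may end at a separation point $X^*$, where the wall shear vanishes, and Goldstein \cite{G} predicted that
\begin{equation}\label{Gold}
\pa_yu(x,0)\sim C\sqrt{X^*-x},\qquad C>0 .
\end{equation}
The local structure at separation is the subject of Problem 5 in \cite[p.~501]{OS}. After an announcement by Caffarelli and E \cite{E}, Dalibard and Masmoudi \cite{DM} proved \eqref{Gold} for a class of prepared data. Shen, Wang and Zhang \cite{SWZ} proved separation for a large class of data, together with the general bound $\pa_yu(x,0)\le C(X^*-x)^{1/4}$. Recently Duong, Ghoul, Iyer and Maekawa \cite{DGIM} constructed solutions with each rate $(X^*-x)^{\ell/2}$, $\ell\in\mathbb N$, and proved that their square-root solution is stable.

With heat transfer the picture is much less clear. Stewartson \cite{S62} found that Goldstein's expansion then becomes inconsistent, and he was led to the following conjecture.

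\smallskip
\noindent\emph{A compressible boundary layer can be singular at a point of zero skin friction only if the heat transfer vanishes at that point.}
\smallskip

Buckmaster \cite{B1} observed that on a cooled wall the expansion can be repaired by logarithms, which formally gives a shear of order $\sqrt{X^*-x}\,|\log(X^*-x)|$. On a heated wall the same expansion gives a negative shear upstream of separation. Nevertheless, computations for heated walls and for the analogous problem of mixed convection looked singular \cite{M,DW,HW}. Local well-posedness for steady compressible layers is studied in \cite{GW}. We know of no rigorous result on the separation rate in the presence of heat transfer.

We show that Stewartson's prediction is the right one for heated walls, and that Buckmaster's law does occur on cooled walls. For a heated wall and \emph{every} monotone inflow for which separation occurs,
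\begin{equation}\label{hot}
\pa_yu(x,0)=\la_1(X^*-x)+O\big((X^*-x)^{1+\delta}\big)
\end{equation}
with some $\la_1\ge0$ and $\delta>0$. No smallness or preparation of the data is required. For a cooled wall, suppose that the layer stays monotone near the wall in the sense of Definition \ref{def}. Then either $\pa_yu(x,0)=O((X^*-x)^{1/2+\delta})$, or
\begin{equation}\label{cold}
\pa_yu(x,0)\sim\sqrt{\frac2\pi}\,\frac{\Gamma(3/4)^2}{\Gamma(1/4)^2}\,\sqrt{\beta(X^*)}\;\pa_yT(X^*,0)\,\sqrt{X^*-x}\,\log\frac1{X^*-x}.
\end{equation}
Moreover, \eqref{cold} holds after every sufficiently weak cooling of a monotone incompressible flow with $\beta\equiv1$ that satisfies \eqref{Gold}. Thus arbitrarily weak heat transfer of either sign destroys the square-root law. The precise statements are Theorems \ref{main} and \ref{walls}. We do not prove that $\la_1>0$, and we do not treat higher derivatives at $X^*$ or other Prandtl numbers.

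The proof shows that, in normalized variables, the wall shear $\la$ solves
\begin{equation}\label{formal}
\la(t)^2=\kappa B\int^t\frac{\la(s)}{\sqrt{t-s}}\,ds+\text{(more regular terms)},
\end{equation}
where $B$ is the temperature gradient at the separation point and $\kappa>0$. Equations of Abel type are familiar in the formal theory; see \cite{B2} for compressible layers and \cite{SSK} for marginal separation. The difficulty is to justify \eqref{formal} for an arbitrary solution of a system that has no comparison principle. We first show, by barriers in Crocco variables, that the velocity approaches the profile $y^2/2$. This step sharpens an idea of \cite{SWZ}: a solution with too much shear could be continued beyond $X^*$. We then improve the approximation by an iteration of Campanato type.

Section 2 constructs solutions and introduces the changes of variables. Section 3 proves separation for heated and weakly cooled walls. Section 4 gives a first bound on the separation rate. Section 5 describes the local behavior and derives \eqref{formal}. Section 6 deduces the separation laws, and Section 7 applies them to the flows of Section 3.

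\section{Local solutions, von Mises and Crocco transformations}

Let $\cK$ be the class of inflow data $u_0,T_0\in C_b^2([0,\infty))$ such that
\begin{gather*}
u_0(0)=0,\quad u_0'(0)>0,\quad u_0'\ge0,\quad u_0(\infty)=U(0),\\
T_0\ \text{is monotone},\quad T_0(0)=1,\quad T_0(\infty)=T_\infty .
\end{gather*}
We write $\tau=\pa_yu$, $\la=\tau|_{y=0}$ and $\theta=T-1$. In the von Mises variables $\psi=\int_0^yu\,dy'$ and $w=u^2$, we have $w_\psi=2\tau$, and \eqref{P} becomes
\begin{equation}\label{VM}
w_x=\sqrt w\,w_{\psi\psi}-2\beta T,\qquad T_x=(\sqrt w\,T_\psi)_\psi .
\end{equation}
We use the standard interior theory of uniformly parabolic equations freely: the estimates of De Giorgi--Nash, Krylov--Safonov and Schauder, the $W^{2,p}$ estimates and Harnack's inequality; see \cite{L}. Put $\psi_1=\min(\psi,1)$.

\begin{proposition}\label{exist}
For data in $\cK$ there are $X^*\in(0,x_0]$ and a solution on $[0,X^*)$ with the following properties.
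\begin{itemize}
\item[1.] $w$ and $T$ are continuous, and smooth for $x,\psi>0$. The function $T$ lies between $1$ and $T_\infty$. For $x>0$, $\tau$ is continuous up to the wall, and $(w,T,\tau)\to(U^2,T_\infty,0)$ as $\psi\to\infty$, locally uniformly in $x$.
\item[2.] $w\le C\psi_1$, and $\inf_\psi w/\psi_1$ is locally bounded below on $[0,X^*)$. If $X^*<x_0$, it is not bounded below on $[0,X^*)$.
\item[3.] If $T_\infty<1$, then $T_y\le0$ and $\tau>0$ for $x>0$.
\end{itemize}
\end{proposition}

\begin{proof}
We follow Oleinik's scheme. The data satisfy $m\psi_1\le w_0\le M\psi_1$ and $|T_0-1|\le C\psi^{1/4}$. Smooth them, and replace $\sqrt w$ by $\sqrt{w_++\e}$. The resulting uniformly parabolic system is solved by Schauder's fixed point theorem, using the De Giorgi--Nash estimate for $T$. The maximum principle bounds $T$ and gives $w\le M\psi_1$.

Choose $K$ large, and then a nondecreasing function $\varphi\le\frac m2\psi_1$ that is smooth for $\psi>0$, equals $\frac m4\psi+K\psi^{4/3}$ near $0$, and is constant for large $\psi$. Near $0$ we have $\sqrt\varphi\,\varphi''\ge\frac49K^{3/2}$. Hence $(1-Cx)\varphi$ is a subsolution for $x\le1/(2C)$ if $C$ is large, and
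\begin{equation}\label{short}
w\ge c\psi_1\quad\text{for }0\le x\le c,\qquad c=c(m,M,\sup\beta T)>0 .
\end{equation}
If $T_\infty<1$, then $T_\psi\le0$ on the wall and at $x=0$, hence everywhere. It follows that $w_\psi$ is a supersolution of a linear equation with nonnegative data, so $w_\psi\ge0$.

Put $W=w+\e$ and $\mathcal D=\pa_x-\pa_\psi(\sqrt W\pa_\psi)$. Then
\begin{align*}
\mathcal DW^{1/4}&=\tfrac1{16}W^{-5/4}W_\psi^2-\tfrac12\beta TW^{-3/4},\\
\mathcal D(\psi+\e)^{1/4}&=\tfrac3{16}W^{1/2}(\psi+\e)^{-7/4}-\tfrac18(\psi+\e)^{-3/4}W^{-1/2}W_\psi .
\end{align*}
Near the wall $W\asymp\psi+\e$, so $W^{1/4}+c(\psi+\e)^{1/4}$ is a supersolution there for small $c$. Thus $|T-1|\le C(\psi+\e)^{1/4}$. Interior estimates let us pass to the limit $\e\to0$. The limits at infinity follow because translates in $\psi$ converge to the solution with constant data.

For the continuity of $w_\psi$ at the wall we use Krylov's boundary argument. Near a wall point, rescale $\psi$ and $w$ by $h$, and $x$ by $h^{3/2}$. Then $w_x=\sqrt w\,w_{\psi\psi}+O(h^{1/2})$ in $[-1,0]\times[0,1]$. Let $m_h$ and $M_h$ be the infimum and supremum of $w/\psi$ there. For large $K$ and $\vartheta=(4K)^{-2}$, the function $(1+4x)\psi+K(\psi^{3/2}-\vartheta^{1/2}\psi)$ is a strict subsolution of $\pa_x-\sqrt w\,\pa_\psi^2$. By Harnack's inequality, one of $w-m_h\psi$ and $M_h\psi-w$ is at least $c(M_h-m_h)-Ch^{1/2}$ on $[-\frac14,0]\times\{\vartheta\}$. By comparison, the oscillation of $w/\psi$ on $[-\frac18,0]\times[0,\vartheta]$ is at most $(1-c)(M_h-m_h)+Ch^{1/2}$. So $w/\psi$ is H\"older continuous up to the wall, and interior gradient estimates give the continuity of $w_\psi$.

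The construction can be restarted as long as $\inf_\psi w/\psi_1$ stays bounded below. The strict inequality in 3 follows from the strong maximum principle.
\end{proof}

\begin{definition}\label{def}
We call $X^*$ a \emph{wall separation point} if $X^*<x_0$, $\liminf_{x\to X^*}\la(x)=0$, and there are $x_1\in(0,X^*)$, $\eta_0\in(0,U(X^*))$ and $A>0$ such that
\begin{equation}\label{S}
\tau>0,\qquad A^{-1}u\le\tau^2\le A,\qquad|\theta|\le A\tau\qquad\text{in }\{x_1\le x<X^*,\ u\le\eta_0\}.
\end{equation}
We take $A$ so large that also $\tau\ge A^{-1}$ in this set at $x=x_1$.
\end{definition}

Near such a point we normalize the pressure gradient. Put $t=-\int_x^{X^*}\beta^{1/3}$, and replace $u,y,\tau$ by $\beta^{-1/3}u$, $\beta^{1/3}y$, $\beta^{-2/3}\tau$. Then $\psi$ is unchanged, and \eqref{VM} becomes
\[
u_t=\tfrac12(u^2)_{\psi\psi}-\frac Gu,\qquad\theta_t=(u\theta_\psi)_\psi,\qquad G=1+\theta+\omega(t)u^2,
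\]
where $\omega=\frac13\beta^{-4/3}\beta'$ is smooth up to $t=0$. We use two forms of this system.

In the Crocco variables $(t,\eta)$, with $\eta=u$, we have $\psi_\eta=\eta/\tau$ and
\begin{gather}
L\theta=0,\qquad L\tau=-\tau G_\eta,\qquad L=\eta\pa_t-\tau^2\pa_\eta^2-G\pa_\eta,\label{Cr}\\
\psi_t=\cF[\psi]:=\frac{G\psi_\eta}{\eta}-\Big(\frac\eta{\psi_\eta}\Big)_\eta .\label{psi}
\end{gather}
We regard $G$ in \eqref{psi} as a given function of $(t,\eta)$. Since $\cF$ has no term of order zero, sub- and supersolutions of \eqref{psi} that increase strictly in $\eta$ can be compared with $\psi$.

In the variables $(t,Y)$, with $Y=(6\psi)^{1/3}$ and $Z=2u/Y^2$, we have $\tau=Zu_Y$ and
\begin{equation}\label{Y}
\tfrac12Y^2u_t=(Zu_Y)_Y-\frac GZ,\qquad\tfrac12Y^2\theta_t=(Z\theta_Y)_Y .
\end{equation}
For $\omega=0$ and $B\in\mathbb R$ there is the stationary solution $u=\frac12y^2+\frac B6y^3$, $\theta=By$. As functions of $Y$ we denote it by $u_B,\theta_B,Z_B$. These are smooth near $0$, with $Z_B=1+O(Y)$ and $\theta_B=BY+O(Y^2)$. Finally, let
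\[
Q_R(t_0)=\{t_0-R^4\le t<t_0,\ 0\le Y\le R\},\qquad Q_R=Q_R(0).
\]

\section{Boundary layer separation}

This section uses the original variables. By an \emph{Oleinik solution} we mean a solution $\bar u$ of the incompressible problem with nondecreasing data, as given by \cite[Theorem 2.1.1]{OS}. On compact intervals before separation, $\bar u_{yy}$ is bounded and $\bar w\asymp\psi_1$. Also $\bar\tau>0$ for $x>0$.

\begin{theorem}\label{sep}
Consider data in $\cK$ and a solution from Proposition \ref{exist}.
\begin{itemize}
\item[1.] Let $T_\infty<1$. If $X^*<x_0$, then $X^*$ is a wall separation point. If an Oleinik solution with the same $u_0$ and $U$ separates at $\bar X<x_0$, then $X^*\le\bar X$.
\item[2.] Let $\bar u$ be an Oleinik solution with $p'=1$ that separates at $\bar X$, before its outer flow vanishes. Take the same $u_0$, $\beta\equiv1$ and $T_\infty=1+\e$. For small $\e>0$, $X^*$ is a wall separation point, with $x_1,\eta_0,A$ independent of $\e$, and $0\le\theta\le\sqrt\e\,\tau$ in the set in \eqref{S}. As $\e\to0$, we have $X^*\to\bar X$, and $\la\to\bar\la$ locally uniformly in $(0,\bar X)$.
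\end{itemize}
\end{theorem}

\begin{remark}
By \cite[Theorem 3.1]{SWZ}, if $U^2=2(x_0-x)$ and $\|u_0'\|_\infty\le c\,x_0^{1/4}$ with a small constant $c$, the Oleinik solution separates before $x_0$. So these flows separate under heating of any strength.
\end{remark}

\begin{proof}
\emph{Comparison with the incompressible flow.} In both cases $\bar u$ has pressure gradient $\bar\beta=\beta\min(1,T_\infty)$. The difference $V=w-\bar w$ satisfies
\[
V_x-\sqrt w\,V_{\psi\psi}-bV=-2(\beta T-\bar\beta)\le0,\qquad b=\frac{\bar w_{\psi\psi}}{\sqrt w+\sqrt{\bar w}}.
\]
On a compact interval where $w,\bar w\asymp\psi_1$, we have $|b|\le C/\psi_1$. Let $\varphi$ be smooth and positive for $\psi>0$, constant for large $\psi$, and equal to $\psi^{1/2}$ or to $\psi-\psi^{4/3}$ near $0$. For large $M$, the operator on the left maps $e^{Mx}\varphi$ to a function bounded below by a positive constant. Dividing by the first choice gives the maximum principle. Hence $V\le0$, $\la\le\bar\la$ and $X^*\le\bar X$.

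In case 2 the right side is $O(\e)$, and the second choice gives $|V|\le C\e\psi_1$. Applying this and \eqref{short} in finitely many steps, we obtain $|V|\le C\e\psi_1$ on any compact subinterval of $[0,\bar X)$. So $X^*\to\bar X$ and $\la\to\bar\la$. Interior gradient estimates, in cylinders of size $\psi_1^{3/2}\times\psi_1$, give $\tau(x,\cdot)\to\bar\tau(x,\cdot)$ uniformly for each $x\in(0,\bar X)$.

\emph{Bounds on the shear.} Let $D=u\pa_x+v\pa_y-\pa_y^2$. Then
\[
D\tau=-\beta\theta_y,\quad D\theta=0,\quad D\theta^2=-2\theta_y^2,\quad D\Phi(x,u)=u\Phi_x-\beta T\Phi_u-\tau^2\Phi_{uu}.
\]
Thus $\tau+\theta^2+Cu$ is a subsolution for large $C$. It is bounded on the wall, so $\tau\le C$ for $x\ge x_1$, for any fixed $x_1>0$.

In case 1 put $X=X^*$, $\e=0$ and $\tau_1=\tau_2=\tau$. In case 2 put $X=\bar X$, $\tau_2=\tau-\theta^2/\e$ and $\tau_1=\tau_2-\theta/\sqrt\e$. In both cases $D\tau_i\ge-C\e$ and $0\le\tau-\tau_i\le2\sqrt\e$. Fix $\eta_0>0$, independent of $\e$, with $4\eta_0<U(X)$. Let
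\[
\Phi_1=c_1u\,(\eta_1(x)-u),\qquad\eta_1(x)=2\eta_0+M(X-x).
\]
For large $M$,
\[
D\Phi_1=c_1\big(-Mu^2-\beta T(\eta_1-2u)+2\tau^2\big)\le c_1(-c\eta_0+2\tau^2).
\]
Choose $x_1$ with $\eta_1(x_1)\le3\eta_0$, then $c_1$ small, and then $\e$ small. We have $\tau_1>\Phi_1$ at $x=x_1$, on the wall and at infinity. At a first contact point we would have $|\tau|\le Cc_1+2\sqrt\e$, hence $D(\tau_1-\Phi_1)>0$, which is impossible. Therefore $\tau_1>\Phi_1$. In particular $\tau>0$ in $\{u\le\eta_0\}$, so this set is a layer adjacent to the wall, and $\tau_1\ge c_1\eta_0^2$ on its upper boundary.

In case 2 we have obtained $\theta\le\sqrt\e\,\tau$ in the layer, and so $\tau_2\ge\tau/2$. In case 1, $A\tau+\theta$ is a supersolution that is positive on the parabolic boundary of the layer for large $A$. So $|\theta|\le A\tau$.

Finally let $\Phi_2=c_2\sqrt{u+h}$, where $0\le h\le\eta_0$ and $c_2\sqrt h<\la$ on $[x_1,X^*)$. Where $\tau_2=\Phi_2$ we have
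\[
D\Phi_2\le-\frac{c_2}{2\sqrt{u+h}}\,(\beta T-2c_2^2).
\]
For small $c_2$ and then small $\e$, the same contact argument gives $\tau_2>\Phi_2$ in the layer. With $h=0$ this completes \eqref{S}. If $\liminf\la>0$, we could take $h>0$ and obtain $w\ge c\psi_1$ up to $X^*$. This contradicts Proposition \ref{exist}.
\end{proof}

\section{A first bound on the separation rate}

In Sections 4--6, $X^*$ is an arbitrary wall separation point and we use the normalized variables. All estimates are asserted for small $|t|$, $\eta$ and $R$. The exponent $\gamma\in(0,\frac12)$ is arbitrary. Up to and including Lemma \ref{abel}, constants depend only on $A,\eta_0,\beta$, on upper and lower bounds for $X^*-x_1$, and on the exponents and constants displayed in the hypotheses.

\begin{theorem}\label{first}
We have $\la(t)\le C|t|^{5/16}$ and $|\theta|\le C\eta^\gamma$. If $\la(t)\le C|t|^{q/4}$ for some $q\ge1$, then in $Q_R$, with $\La=R^q$,
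\begin{equation}\label{flat}
|2u-Y^2|\le C(\La^2+Y^{2+2\gamma}),\qquad|\tau-Y|\le C(\La+Y^{1+2\gamma}).
\end{equation}
\end{theorem}

\subsection{Barriers for the shear and the temperature}

We remove the coupling term in \eqref{Cr} by Bernstein's device. By \eqref{S} there is $k>0$ with $k\theta^2\le\tau/2$. Put $\tau_\pm=\tau\pm k\theta^2$. Since $L\theta^2=-2\tau^2\theta_\eta^2$ and $L\tau=-\tau\theta_\eta+O(1)$,
\begin{equation}\label{bern}
L\tau_+\le C,\qquad L\tau_-\ge-C .
\end{equation}

\begin{lemma}\label{lower}
We have $\tau\ge\sqrt{2\eta}\,(1-C\eta^\gamma)$.
\end{lemma}

\begin{proof}
Let $\Phi=\sqrt{2\eta}\,f$ on $[0,\eta_1]$, where $f=(1+K(\eta/\eta_1)^\gamma)^{-1}$. Using $\eta f'=-\gamma f(1-f)$, we compute
\[
\sqrt{2\eta}\,(\Phi^2\Phi''+\Phi')=f(1-f)\big(1+f-2\gamma+4\gamma^2f^2(1-2f)\big)\ge(1-2\gamma)f(1-f).
\]
By \eqref{S} we can fix $K$, independently of $\eta_1$, so that $\Phi<\tau_-$ at $\eta=\eta_1$. The same inequality holds on the wall, and at the initial time if $\eta_1$ is small. At a first contact point, $\tau\le2\sqrt{2\eta}$. There $\theta=O(\sqrt\eta)$, so $\tau^2=\Phi^2+O(\eta^{3/2})$ and $G=1+O(\sqrt\eta)$. Hence
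\[
L(\tau_--\Phi)\ge\Phi^2\Phi''+\Phi'-C\ge c\,\eta_1^{-1/2}-C>0
\]
for small $\eta_1$, a contradiction.
\end{proof}

\begin{lemma}\label{barrier}
For $t\le t_0<0$ let $\Omega_\alpha=K\eta^\alpha+(\eta^2+t_0-t)^{\alpha/2}$, with $K$ large. Then $L\Omega_\gamma\ge\eta^{\gamma-1}$, and $|\theta|\le C\eta^\gamma$. If $\la(t)\le C|t|^{q/4}$ with $q\ge1$, then
\begin{equation}\label{typeI}
\tau\le C(|t|^{q/4}+\sqrt\eta).
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
L\eta^\alpha=\alpha\tau^2\eta^{\alpha-2}\Big(1-\alpha-\frac{G\eta}{\tau^2}\Big),\qquad\big|L(\eta^2+t_0-t)^{\alpha/2}\big|\le C\tau^2\eta^{\alpha-2}.
\]
By \eqref{S}, $G\eta/\tau^2=\eta/\tau^2+O(\sqrt\eta)$. So Lemma \ref{lower} gives $L\Omega_\gamma\ge\eta^{\gamma-1}$. In the same way $L\Omega_{1/2}\ge\eta^{-1/2}$ wherever $\tau^2\ge4\eta$.

The maximum principle gives $|\theta|\le C\Omega_\gamma$. It also gives $\tau_+<C|t_0|^{q/4}+C\Omega_{1/2}$ for large $C$: this holds on the parabolic boundary, and at a contact point $\tau^2\ge4\eta$, so \eqref{bern} gives a contradiction. Now put $t=t_0$.
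\end{proof}

\subsection{Barriers for the stream function}

For $m\ge0$ and $\frac12\le g\le\frac32$, put
\[
\Psi(\eta;m,g)=\int_0^\eta\frac{\eta'\,d\eta'}{\sqrt{m+2g\eta'}},\qquad\Psi_*(\eta)=\Psi(\eta;0,1)=\tfrac16(2\eta)^{3/2}.
\]
Then
\begin{equation}\label{Psi}
\cF[\Psi]=\frac{G-g}{\sqrt{m+2g\eta}},\qquad-\pa_m\Psi\asymp\frac{\eta^2}{(m+\eta)^{3/2}} .
\end{equation}
By the two lemmas above there is $C_1$ such that, if $C_1s^\gamma\le\e\le\frac12$, then
\begin{equation}\label{eps}
|G-1|\le\e/2,\qquad\tau^2\ge2(1-\e)\eta\qquad\text{for }\eta\le s .
\end{equation}
In particular, \emph{the deficit $d=\Psi(\cdot\,;0,1-\e)-\psi$ is nonnegative and nondecreasing in $\eta\in[0,s]$.} The next lemma reads off the wall shear from the values of $\psi$ on one line.

\begin{lemma}\label{wall}
Let $C_1s^\gamma\le\e\le\frac12$, $0<m\le s$ and $t_1<t_0<0$.
\begin{itemize}
\item[(a)] If $\psi(t,s)\ge\Psi(s;m,1-\e)$ on $[t_1,t_0]$ and $t_0-t_1\ge Cs^2\e^{-1}|\log s|$, then $\la(t_0)^2\le m$.
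\item[(b)] If $\psi(t,s)\le\Psi(s;m,1+\e)$ on $[t_1,t_0]$ and $t_0-t_1\ge C(s^2+ms/\e)$, then $\la(t_0)^2\ge m$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{Psi} and \eqref{eps}, $\Psi(\eta;M(t),1-\e)$ is a subsolution on $[0,s]$ when $0\le-M'\le c\e(M+s)/s^2$. Start from a constant $M(t_1)\ge\sup\tau^2$ and decrease $M$ to $m$; this takes time at most $Cs^2\e^{-1}|\log s|$. We obtain $\psi(t_0,\cdot)\ge\Psi(\cdot\,;m,1-\e)$. Since $\psi\sim\eta^2/(2\la)$ as $\eta\to0$, the claim follows.

(b) The function $\Psi(\eta;0,1+\e)+h(t)$ is a supersolution when $h'=-c\e s^{-1/2}$. It lies above $\psi$ at $t_1$ if $h(t_1)=C\e s^{3/2}$, and $h$ reaches $0$ in time $Cs^2$. From then on use the supersolution $\Psi(\eta;M(t),1+\e)$, where $M$ increases from $0$ to $m$ with $0\le M'\le c\e/s$.
\end{proof}

\begin{lemma}\label{harnack}
Put $\la(0)=0$. For each $\mu>0$ there is $C$ such that, for $t_0\le0$ and small $s$,
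\[
\Psi_*(s)-\psi(t_0-\mu s^2,s)\le C\big(\la(t_0)^2s^{1/2}+s^{3/2+\gamma}\big).
\]
\end{lemma}

\begin{proof}
Let $\e=C_1(3s)^\gamma$. Rescale $\eta,t,\psi,\tau^2$ by $s,s^2,s^{3/2},s$, so that $s=1$. Put $t_1=t_0-\mu$ and $\delta=\min(d(t_1,1),\delta_0)$. It suffices to prove $\delta\le C(\la(t_0)^2+\e)$ for some fixed $\delta_0>0$, because $d$ is bounded.

Fix a small $\ell>0$ depending on $\mu$. Let $\eta_c(t)$ decrease smoothly from $2$ to $\ell$ during the first half of $[t_1,t_0]$, and then remain constant. Put
\[
\varphi=e^{-M(t-t_1)}\big(1-4\ell^{-2}(\eta-\eta_c(t))^2\big)_+^3,\qquad\Psi_-=\Psi(\cdot\,;0,1-\e).
\]
For small $\delta_0$, on $[\ell/2,3]$ we have
\[
\cF[\Psi_--\delta\varphi]=O(\e)-\delta(a_1\varphi_{\eta\eta}+a_2\varphi_\eta),\qquad a_1\asymp1,\quad|a_2|\le C .
\]
For large $M$ we have $\varphi_t\le a_1\varphi_{\eta\eta}+a_2\varphi_\eta$. So $\Psi_--\delta\varphi+C\e(t-t_1)$ is a supersolution. It lies above $\psi$ on the parabolic boundary, since $d\ge0$ and $d(t_1,\eta)\ge\delta$ for $\eta\ge1$. Hence $\psi(t,\ell)\le\Psi_*(\ell)+C\e-c\delta$ on the second half of $[t_1,t_0)$.

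Suppose that $\delta\ge C'\e$ with $C'$ large. Then the last bound implies $\psi(t,\ell)\le\Psi(\ell;c'\delta\ell,1+c'\delta)$, with $c'\delta\ge\e$. The waiting time in Lemma \ref{wall}(b) is $2C\ell^2\le\mu/4$. So $\la^2\ge c'\delta\ell$ on the last quarter of $[t_1,t_0)$. Let $t\to t_0$, using $\liminf\la=0$ when $t_0=0$.
\end{proof}

\subsection{Proof of Theorem \ref{first}}

First take $\gamma=\frac13$. Let $t_0=-s^2$ and $s'=s^{7/6}$. For $t\in[2t_0,t_0]$, apply Lemma \ref{harnack} with final time $0$ and height $|t|^{1/2}$. By the monotonicity of the deficit and \eqref{Psi},
\[
\psi(t,s')\ge\Psi_*(s')-Cs^{11/6}\ge\Psi\big(s';C's^{5/4},1-s^{1/6}\big).
\]
The waiting time in Lemma \ref{wall}(a) is $Cs^{13/6}|\log s|<s^2$. So $\la(t_0)^2\le C's^{5/4}$, which is the first claim.

Now let $\gamma$ be arbitrary and $\la\le C|t|^{q/4}$. We claim that $V=\Psi_*-\psi$ satisfies
\begin{equation}\label{V}
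|V|\le C\big(|t|^{q/2}\eta^{1/2}+\eta^{3/2+\gamma}\big).
\end{equation}
The lower bound is Lemma \ref{lower}. Where $|t|\le\eta^2$ we have $\tau\asymp\sqrt\eta$ by \eqref{typeI}, and so
\[
V_t=a_1V_{\eta\eta}+a_2V_\eta+O(\eta^{\gamma-1/2}),\qquad a_1\asymp1,\quad|a_2|\le C/\eta .
\]
For a large fixed $M$ and all $K\ge1$, the function $K\eta^{3/2+\gamma}(1+Mt/\eta^2)$ is a supersolution in $\{2M|t|\le\eta^2\le\eta_1^2\}$. For large $K$ it lies above $V$ on the parabolic boundary, by Lemma \ref{harnack} with $\mu=1/(2M)$ and $t_0=0$. This proves \eqref{V} in that set. Elsewhere \eqref{V} is Lemma \ref{harnack} with $t_0=t+\mu\eta^2$. Since $6V=(2u)^{3/2}-Y^3$, the first bound in \eqref{flat} follows.

We next record the interior estimates. Let $(t,Y)\in Q_R$ with $Y\ge\La$, and put
\[
\mathcal N=[t-Y^4,t]\times[Y/2,2Y],\qquad[f]=|f|+Y|f_Y|+Y^2|f_{YY}| .
\]
In $\mathcal N$ we have $Z\asymp1$. After rescaling $\mathcal N$ to unit size, \eqref{VM} is uniformly parabolic. The H\"older estimates and a Schauder bootstrap bound all derivatives of $Z$ and $\theta$ in the interior. So, for bounded $B$, the pair $(Z-Z_B,\theta-\theta_B)$ solves a linear parabolic system with smooth coefficients and diagonal principal part. The first equation has the source $\omega u^2=O(Y^4)$. In the second, $Z-Z_B$ enters with coefficients $O(Y)$, because $\theta_B=O(Y)$. Hence
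\begin{equation}\label{int}
\begin{aligned}
[Z-Z_B]&\le C\sup_{\mathcal N}\big(|Z-Z_B|+|\theta-\theta_B|\big)+CY^4,\\
[\theta-\theta_B]&\le C\sup_{\mathcal N}\big(Y|Z-Z_B|+|\theta-\theta_B|\big)+CY^5 .
\end{aligned}
\end{equation}
With $B=0$ we obtain
\begin{equation}\label{int0}
[Z-1]\le C(\La^2Y^{-2}+Y^{2\gamma}),\qquad[\theta]\le CY^{2\gamma}.
\end{equation}
As $\tau=Y(Z^2+\frac12YZZ_Y)$, this gives the second bound in \eqref{flat} for $Y\ge\La$. For $Y\le\La$ it follows from \eqref{typeI}. \qed

\section{Local behavior near the separation}

For $1<p\le4$ we say that $\cH_p$ holds if, in $Q_R$ for all small $R$,
\[
\la+|\theta-\theta_B|\le CR^p,\qquad|u-u_B|\le C(R^{2p}+R^pY^2).
\]

\begin{theorem}\label{local}
There is $B\in\mathbb R$ such that $\cH_p$ holds for every $p<2$. In the original variables, with $\beta_*=\beta(X^*)$ and $B_*=\beta_*^{1/3}B$, we have for every $\e>0$
\[
T(X^*,y)=1+B_*y+O(y^{2-\e}),\qquad u(X^*,y)=\tfrac12\beta_*y^2+\tfrac16\beta_*B_*y^3+O(y^{4-\e}).
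\]
\end{theorem}

\subsection{The model operator}

Both equations in \eqref{Y} will be compared with
\[
\cM=\tfrac12Y^2\pa_t-\pa_Y^2 .
\]

\begin{lemma}\label{model}
Let $V$ be continuous in $Q_R(t_0)$, with $V=0$ on $Y=0$.
\begin{itemize}
\item[(a)] If $|V|\le NR$ and $|\pa_t^j\cM V|\le C_jNR^{-1-4j}$ for all $j\ge0$, then $|\pa_t^jV|\le C_j'NR^{-4j}Y$ in $Q_{R/2}(t_0)$. If $\cM V=0$, then also $V=V_Y(t,0)Y+O(NY^5/R^4)$ there.
\item[(b)] If $|\cM V|\le H(Y)$ and $V$ vanishes on the parabolic boundary, then
\[
|V|\le\int_0^R\min(Y,Y')H(Y')\,dY' .
\]
\item[(c)] If $|V|\le NR$ and $|\cM V|\le NY/R^2$, then the oscillation of $V/Y$ on any $Q_r(t_1)\subset Q_{R/2}(t_0)$ is at most $CN(r/R)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $R=N=1$. In (b) the right side is a stationary supersolution. By exhaustion it also yields a solution with zero data for every bounded source.

For (a), mollify in $t$ and test the equation with $V$ and $V_t$ times cutoffs. This bounds $\iint(V_Y^2+Y^2V_t^2)$ and $\sup_t\int V_Y^2$ on a smaller cylinder in terms of $\iint Y^2V^2$ and the source. Apply this to $\pa_t^jV$ successively; all these functions are bounded. Then integrate $V_{YY}=\frac12Y^2V_t-\cM V$, and its $t$-derivatives, in $Y$.

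For (c), splitting $V$ by (a) and (b) shows that $V/Y$ is locally bounded. Split $V-\mu Y$ in the same way on $Q_r(t_1)$, where $\mu$ is a value of $V/Y$ there. The oscillation $o(r)$ satisfies $o(\vartheta r)\le C\vartheta^4o(r)+Cr^2$ for $\vartheta\le\frac12$. Fix a small $\vartheta$ and iterate.
\end{proof}

The Poisson kernel of $\cM$ is the probability density in $s>0$
\[
\Pi(s,Y)=c\,Ys^{-5/4}e^{-Y^4/(32s)} .
\]
Its Laplace transform at $z>0$ is $E(z^{1/4}Y)$, where
\[
E''=\tfrac12Y^2E,\qquad E(Y)=\frac{2^{3/4}}{\Gamma(1/4)}\,\xi^{1/4}K_{1/4}(\xi),\qquad\xi=\frac{Y^2}{2\sqrt2}.
\]
The classical integral $\int_0^\infty\xi^{1/2}K_{1/4}(\xi)^2d\xi=2^{-1/2}\Gamma(3/4)^2$ gives
\begin{equation}\label{kappa}
\kappa:=\frac2{\sqrt\pi}\int_0^\infty YE(Y)^2\,dY=4\sqrt{\frac2\pi}\,\frac{\Gamma(3/4)^2}{\Gamma(1/4)^2}.
\end{equation}

\subsection{The Abel equation at one scale}

We write $O_+(X)$ for a quantity bounded by $CR^\delta X$ with some $\delta>0$.

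\begin{proposition}\label{one}
Assume $\cH_p$, and put $\La=R^p$ and $N=\La^2+R^2\La$. For $-(R/10)^4\le t<0$,
\begin{equation}\label{Abel1}
\la(t)^2=\kappa B\int_{-R^4}^t\frac{\la(s)}{\sqrt{t-s}}\,ds+2S(t)+F(t)+O_+(\La^2),
\end{equation}
where
\[
|S^{(j)}|\le C_jNR^{-4j},\qquad F=O_+(R^2\La),\qquad F(t)-F(t')=O_+(\La|t-t'|^{1/2}).
\]
The exponent $\delta$ is uniform for $p$ in compact subsets of $(1,4]$.
\end{proposition}

\begin{proof}
Let $p_0=\min(p-1,1)$. Choose $\sigma\in(0,\frac1{20}]$ small and $\gamma\in[\frac25,\frac12)$ close to $\frac12$, so that
\[
p(1-3\sigma)>1,\qquad p\big(1-2\gamma(1-\sigma)\big)\le p_0/2 .
\]
We use the lengths $\vs=\La^{1-\sigma}$, $\rho=\La^{1-2\sigma}$ and $\rho'=\La^{1-3\sigma}$, so that $\La\ll\vs\ll\rho\ll\rho'\ll R$. Let $\zeta$ be smooth, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$.

\smallskip
\emph{Step 1. Linearization.} Put $f=u-u_B$, $\phi=\theta-\theta_B$ and $e=\La^2Y^{-2}+\La$. For $\La\le Y\le R$, \eqref{int} gives $[Z-Z_B]\le Ce$ and $[\phi]\le C\La$. Since $\cM\phi=\pa_Y\big((Z-1)\phi_Y+(Z-Z_B)\pa_Y\theta_B\big)$, we obtain
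\begin{equation}\label{lin1}
|\cM\phi|\le Ce/Y,\qquad|\tau-Y|\le C(\La^2/Y+Y^2).
\end{equation}
The right side of the first equation in \eqref{Y} is a smooth function of $(Z,YZ_Y,Y^2Z_{YY},G)$. Its linearization at $(1,0,0,1)$ gives
\[
\tfrac12Y^2f_t=f_{YY}+\frac2Yf_Y-\phi-\tfrac14\omega Y^4+O\big((Y+e)e\big).
\]
Hence $P=Yf\zeta(Y/\La)$ satisfies, in all of $Q_R$,
\begin{equation}\label{lin2}
\cM P=-Y\phi-\tfrac14\omega Y^5+O(R\La Y+H),\qquad H=\La^4Y^{-3}\mathbf 1_{Y\ge\La}+\La^2 .
\end{equation}
Note that
\begin{equation}\label{H}
\int_0^R\min(Y,Y')H(Y')\,dY'\le C(\La^3+R\La^2Y)\le C\La^{2+\sigma}Y\qquad\text{for }Y\ge\vs/2 .
\end{equation}

\emph{Step 2. The velocity near the wall.} We claim that for $t_0\ge-R^4/2$ and $t_0-\rho^4/2\le t\le t_0$,
\begin{equation}\label{inner}
|2f(t_0,\vs)-\la(t_0)^2|+|\la(t)^2-\la(t_0)^2|\le C\La^{2+\sigma}.
\end{equation}
In $Q_{\rho'}(t_0)$ we have $|P|\le C\La^2Y$ and $|\cM P|\le C(\La Y+H)$. By Lemma \ref{model}(a),(b) and \eqref{H}, there is a number $\mu=O(\La^2)$ such that
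\[
2f=\mu+O(\La^{2+\sigma})\qquad\text{in }Q_\rho(t_0)\cap\{Y\ge\vs/2\}.
\]
The same holds for $2u-Y^2$, since $2u_B-Y^2=O(\rho^3)$. Take $s=\vs^2/2$ and $\e=\La^{3\sigma}$. For $t_0-\rho^4\le t\le t_0$ and $0\le m\le C\La^2$,
\begin{align*}
\psi(t,s)&=\Psi_*(s)-\tfrac14\mu\vs+O(\La^{2+\sigma}\vs),\\
\Psi(s;m,1\pm\e)&=\Psi_*(s)-\tfrac14m\vs+O(\La^{2+\sigma}\vs).
\end{align*}
The second line uses $3\Psi(s;m,1)=(s-m)\sqrt{2s+m}+m^{3/2}$. Lemma \ref{lower} gives $\mu\ge-C\La^{2+\sigma}$. Apply Lemma \ref{wall}(a) with $m=\mu+C'\La^{2+\sigma}$, and Lemma \ref{wall}(b) with $m=\mu-C'\La^{2+\sigma}$ if this is positive. The waiting times are $O(\La^{4-7\sigma}|\log\La|)\ll\rho^4$. So $\la^2=\mu+O(\La^{2+\sigma})$ on $[t_0-\rho^4/2,t_0]$, which proves \eqref{inner}.

\smallskip
\emph{Step 3. The temperature near the wall.} We claim that
\begin{equation}\label{temp}
\theta=B(\tau-\la)+O_+(\La)\qquad\text{for }t\ge-R^4/2,\ Y\le4\vs .
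\end{equation}
Let $V_\pm=\pm(\theta-B\tau+B\la(t_0))+k|B|\theta^2$. By \eqref{bern}, $LV_\pm\le C$. The Crocco cylinder $\{t_0-R^4\le t\le t_0,\ \eta\le R^2\}$ lies in $Q_{CR}$. There $V_\pm\le C(\La+R^2)\le CR^{1+p_0}$, by $\cH_p$, \eqref{lin1} and \eqref{flat}. On the wall, \eqref{inner} gives
\[
V_\pm\le C\La^{1+\sigma/2}+C\La\rho^{-2\gamma}(t_0-t)^{\gamma/2}.
\]
Since $R^{p_0}L\Omega_\gamma\ge1$ in the cylinder, the maximum principle yields
\[
V_\pm\le C\La^{1+\sigma/2}+C(\La\rho^{-2\gamma}+R^{p_0})\,\Omega_\gamma .
\]
At $t=t_0$ and $Y\le4\vs$ we have $\Omega_\gamma\le C\vs^{2\gamma}$. So \eqref{temp} follows from the choice of $\sigma$ and $\gamma$.

\smallskip
\emph{Step 4. The temperature away from the wall.} Let $\la_R=\la\mathbf 1_{[-R^4,0)}$ and
\[
\phi_0(t,Y)=-B\int_0^\infty\Pi(s,Y)\la_R(t-s)\,ds .
\]
Then $\cM\phi_0=0$ and $|\phi_0|\le C\La\min(1,R^4/Y^4)$. Let $t\ge-R^4/2$ and $\vs/2\le Y\le4\vs$. By \eqref{temp} and \eqref{lin1}, $\phi=-B\la(t)+O_+(\La)$. The same holds for $\phi_0$, by \eqref{inner} and the bound $\int_{\rho^4/2}^\infty\Pi\,ds\le CY/\rho$. The interior gradient estimate then gives $\pa_Y(\phi-\phi_0)=O_+(\La/\vs)$ for $\vs\le Y\le2\vs$. Thus, in $Q_{R/2}$,
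\[
\big|\cM\big((\phi-\phi_0)\zeta(Y/\vs)\big)\big|\le O_+(\La\vs^{-2})\mathbf 1_{\vs\le Y\le2\vs}+CeY^{-1}\mathbf 1_{Y\ge\vs}.
\]
We have $\int_\vs^Re\,dY=O_+(\La)$. So Lemma \ref{model}(b) gives, in $Q_{R/2}$,
\begin{equation}\label{phi}
\phi=\phi_0+\phi_1+O_+(\La)+O(\La)\mathbf 1_{Y\le2\vs},
\end{equation}
where $\cM\phi_1=0$, $\phi_1(t,0)=0$ and $|\phi_1|\le C\La$. By Lemma \ref{model}(a), in $Q_{R/4}$,
\begin{equation}\label{phi1}
\phi_1=b(t)Y+O(\La Y^5/R^5),\qquad|b^{(j)}|\le C_j\La R^{-1-4j}.
\end{equation}

\emph{Step 5. The velocity away from the wall.} Insert \eqref{phi} in \eqref{lin2}, and write $P=P_0+P_1+P_2+P_3$ in $Q_{R/4}$. Here $P_0$ solves $\cM P_0=-Y\phi_0$ on the half-line, with zero data at $Y=0$ and at $t=-R^4$. The functions $P_2$ and $P_3$ vanish on the parabolic boundary of $Q_{R/4}$ and carry the errors:
\[
\cM P_2=O_+(\La Y),\qquad\cM P_3=O(H+\La Y\mathbf 1_{Y\le2\vs}).
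\]
By Lemma \ref{model}(b) and \eqref{H},
\[
P_0/Y=O(R^2\La),\qquad P_2/Y=O_+(R^2\La),\qquad P_3/Y=O_+(\La^2)\ \text{ for }Y\ge\vs .
\]
The remaining part satisfies $\cM P_1=-Y\phi_1-\frac14\omega Y^5$ and $|P_1|\le CNR$. By Lemma \ref{model}(a), $S=\pa_YP_1(\cdot,0)$ has the stated bounds. Integrating the equation in $Y$, we find in $Q_{R/8}$
\begin{equation}\label{P1}
P_1/Y=S(t)+\tfrac1{12}b(t)Y^3+\tfrac1{40}S'(t)Y^4+O(Y^6+NY^7/R^7).
\end{equation}
By Lemma \ref{model}(c), $F=2\pa_YP_2(\cdot,0)$ has the stated bounds.

By Lemma \ref{model}(c) and \eqref{P1}, the values of $(P_0+P_1+P_2)/Y$ at $Y=\vs$ and at $Y=0$ differ by $O(\La\vs^2+N\vs^3/R^3)=O_+(\La^2)$. With \eqref{inner} this gives
\[
\la^2=2\pa_YP_0(t,0)+2S+F+O_+(\La^2).
\]
Finally, take the Laplace transform of the equation for $P_0$, multiply by $E(z^{1/4}Y)$ and integrate. We obtain
\[
\pa_Y\widehat P_0(z,0)=B\,\widehat\la_R(z)\,z^{-1/2}\int_0^\infty YE(Y)^2\,dY .
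\]
Since $z^{-1/2}$ is the transform of $(\pi t)^{-1/2}$, this proves \eqref{Abel1}.
\end{proof}

The next lemma shows that a better bound on the wall shear improves all the estimates.

\begin{lemma}\label{improve}
Assume $\cH_p$ with $p<4$, and $\la\le C|t|^{q/4}$ with $q>p$. Then $\cH_{\min(p+\delta,4)}$ holds, where $\delta>0$ depends only on lower bounds for $p-1$ and $q-p$.
\end{lemma}

\begin{proof}
We keep the notation of the last proof. Now $\la$ and $\phi_0$ are $O_+(\La)$, and $P_0$ obeys the same bounds as $P_2$. So \eqref{Abel1} gives $S=O_+(N)$, and by interpolation $S'=O_+(N/R^4)$. For some $\delta>0$ we therefore have, in $Q_{R/10}$,
\begin{align*}
|\phi-b(t)Y|&\le C\La\big(R^\delta+(Y/R)^5\big),\\
|f|&\le C\big(|b(t)|Y^3+Y^6\big)+CN(Y/R)^4\big(R^\delta+(Y/R)^3\big)+CR^\delta(\La Y^2+\La^2).
\end{align*}
For $Y\ge2\vs$, the first bound follows from \eqref{phi} and \eqref{phi1}. The second follows from \eqref{P1} and Lemma \ref{model}(c), because the wall value of $(P_0+P_1+P_2)/Y$ is $\frac12\la^2+O_+(\La^2)$. For $Y\le2\vs$, both follow from \eqref{temp} and from \eqref{flat} with exponent $q$.

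Let $r=R^{1+\delta/10}$, and define $p'=p+\delta/(10+\delta)$, so that $r^{p'}=\La(r/R)^{p+1}$. Put $b_r=b(0^-)$. In $Q_r$ we obtain $|\phi-b_rY|\le C\La(r/R)^5\le Cr^{p'}$. Comparing the scales $r$ and $r/2$ gives $|b_r-b_{r/2}|\le Cr^{p'-1}$. Also $b_r\to0$ as $r\to0$, by \eqref{phi1}. Hence $|b(t)|\le Cr^{p'-1}$ and $|\phi|\le Cr^{p'}$ in $Q_r$.

In $Q_r$, the term containing $N$ is at most $C\La^2(r/R)^7\le Cr^{2p'}$ if $p\le2$. It is at most $C\La Y^2(r/R)^5\le Cr^{p'}Y^2$ if $p\ge2$. So $\cH_{\min(p',q,4)}$ holds.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

Take $\La=R^{5/4}$ and $\gamma=\frac{12}{25}$ in Theorem \ref{first}. By \eqref{int0},
\[
\big|\cM\big(\theta\zeta(Y/\La)\big)\big|\le CY^{2\gamma-2}(\La^2Y^{-2}+Y^{2\gamma})\mathbf 1_{Y\ge\La}.
\]
Also $|\theta|\le C\La^{2\gamma}=CR^{6/5}$ for $Y\le2\La$. By Lemma \ref{model}(b), $\theta=V+O(R^{6/5})$ in $Q_R$, where $\cM V=0$, $V(t,0)=0$ and $|V|\le CR^{24/25}$. Put $r=R^{21/20}$. Lemma \ref{model}(a) gives a number $b_r$ with
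\[
|\theta-b_rY|\le CR^{6/5}+CR^{24/25}(r/R)^5\le Cr^{8/7}\qquad\text{in }Q_r .
\]
Comparing dyadic scales, we find that $b_r$ has a limit $B$, and $|b_r-B|\le Cr^{1/7}$. Together with \eqref{flat}, this proves $\cH_{8/7}$.

Suppose that $\cH_p$ holds with $p<2$. Then $R^2\La=O_+(\La^2)$, and \eqref{Abel1} reads $\la^2=2S+O_+(\La^2)$. Since $\la\to0$, it follows that
\[
\la(t)^2\le C\La^2(R^\delta+|t|/R^4).
\]
Choosing $R$ with $|t|=R^{4+\delta}$, we obtain $\la\le C|t|^{q/4}$ with $q=(4p+2\delta)/(4+\delta)>p$. Lemma \ref{improve} now increases $p$. The gain is uniform on compact subsets of $(1,2)$, so each $p<2$ is reached in finitely many steps.

The limits at $t=0$ exist for $Y>0$ by interior estimates. Their expansions follow from $\cH_p$ and $y=\int_0^YZ^{-1}dY'$, where $Z\ge c$. \qed

\section{The separation laws}

\begin{theorem}\label{main}
Let $X^*$ be a wall separation point, and let $B_*=\pa_yT(X^*,0)$. There is $\delta>0$ such that the following holds in the original variables.
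\begin{itemize}
\item[1.] If $B_*<0$, then \eqref{hot} holds with some $\la_1\ge0$. The remainder in the expansion of $u(X^*,y)$ in Theorem \ref{local} improves to $O(y^{6-\e})$.
\item[2.] If $B_*>0$, then either \eqref{cold} holds or $\pa_yu(x,0)=O((X^*-x)^{1/2+\delta})$.
\item[3.] If $B_*=0$, then $\pa_yu(x,0)^2=c_0(X^*-x)+O((X^*-x)^{1+\delta})$ with some $c_0\ge0$.
\end{itemize}
In particular, Goldstein's law \eqref{Gold} can hold only if $B_*=0$.
\end{theorem}

We use one elementary fact twice. If, for every small $h$, a function lies within $Ch^{1+\delta}$ of some affine function on $[-h,0)$, then it equals a fixed affine function up to $O(|t|^{1+\delta})$. This follows by comparing dyadic values of $h$.

\subsection{The equation at Goldstein's scale}

Fix a small $t_1>0$. For $-t_1\le t<0$ put
\[
\xi=\log\frac{t_1}{|t|},\qquad\la(t)=a(\xi)\sqrt{|t|},\qquad J(\xi)=\int_0^\xi a,
\]
and let $a=0$ for $\xi<0$. By Theorem \ref{first}, $0\le a\le Ce^{\xi/4}$.

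\begin{lemma}\label{abel}
There are $a_0\in\mathbb R$, $\delta>0$ and a universal kernel $k_0$, with $|k_0(\xi)|\le Ce^{-|\xi|}(1+|\xi|^{-1/2})$, such that for $\xi\ge0$
\begin{equation}\label{a}
a^2=a_0+\kappa B\big(\tfrac12J+k_0*a\big)+O(e^{-\delta\xi}).
\end{equation}
\end{lemma}

\begin{proof}
Let $I(t)=\int_{-t_1}^t\la(s)(t-s)^{-1/2}ds$. Let $\delta$ be admissible in Proposition \ref{one} for all $p\in[\frac32,2]$, and take $p=2-\delta/8$. Then $N\le2R^{4-\delta/4}$. For $t\ge-(R/10)^4$, the part of $I$ coming from $s<-R^4$ has second derivative $O(R^{p-6})=O(N/R^8)$.

Let $h=R^{4+\delta/2}$. By \eqref{Abel1}, on $[-h,0)$ the function $\la^2-\kappa BI$ differs from an affine function by at most
\[
CN(R^\delta+h^2/R^8)\le CR^{4+3\delta/4}.
\]
Since $\la\to0$, we conclude, with a smaller $\delta$, that
\[
\la^2=\kappa B\big(I(t)-I(0)\big)+a_0|t|+O(|t|^{1+\delta}).
\]
The substitution $s=te^{\xi'}$ gives $I(t)-I(0)=|t|\,(\frac12J+k_0*a)(\xi)$, where
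\[
k_0(\xi')=e^{\xi'}\big((1-e^{-\xi'})^{-1/2}-1\big)-\tfrac12\quad(\xi'>0),\qquad k_0(\xi')=-e^{\xi'}\quad(\xi'<0).\qedhere
\]
\end{proof}

\begin{lemma}\label{dich}
Let $B\ne0$. If $J(\infty)=\infty$, then $B>0$ and $a(\xi)\sim\frac14\kappa B\xi$. If $J(\infty)<\infty$, then $a_0+\frac12\kappa BJ(\infty)=0$ and $a$ decays exponentially.
\end{lemma}

\begin{proof}
Let $a^*(\xi)=\sup_{\xi'}e^{-|\xi-\xi'|/2}a(\xi')$, which is finite. Both $|k_0*a|(\xi')$ and $|J(\xi')-J(\xi)|$ are at most $Ce^{|\xi-\xi'|/2}a^*(\xi)$. So \eqref{a} gives $(a^*)^2\le C(1+J+a^*)$. Hence $a^*\le C\sqrt{1+J}$, and
\begin{equation}\label{aJ}
a^2=\tfrac12\kappa BJ+O(\sqrt{1+J}).
\end{equation}
If $J\to\infty$, this forces $B>0$. Then $(\sqrt J)'=a/(2\sqrt J)\to\frac12\sqrt{\kappa B/2}$, which gives $a\sim\frac14\kappa B\xi$.

Suppose that $J(\infty)<\infty$. Then $a$ is bounded and integrable. Since $k_0\in L^{3/2}$ and $a\in L^3$, we have $k_0*a\to0$. So $a^2$ tends to $a_0+\frac12\kappa BJ(\infty)$, and this limit must be zero. Now \eqref{a} becomes
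\begin{equation}\label{tail}
\frac12\int_\xi^\infty a=k_0*a-\frac{a^2}{\kappa B}+O(e^{-\delta\xi}).
\end{equation}
Let $\varphi(\xi)=\int_0^{\min(\xi,n)}e^{\mu\xi'}d\xi'$, with $\mu>0$ small. Multiply \eqref{tail} by $\varphi'$ and integrate. We obtain
\[
\frac12\int a\varphi\le C\int a\,(1+\mu\varphi)+C,
\]
with $C$ independent of $n$ and $\mu$. Fix $\mu$ small enough to absorb the term in $\varphi$, and let $n\to\infty$. Then $\int ae^{\mu\xi}<\infty$. So $\int_\xi^\infty a$ decays exponentially, and by H\"older's inequality so does $k_0*a$. By \eqref{tail}, so does $a^2$.
\end{proof}

\subsection{Below Goldstein's scale}

For $B<0$ the Abel equation has a maximum principle. It lets us neglect the quadratic term.

\begin{lemma}\label{smooth}
Let $B<0$, and assume $\cH_p$ with $2<p\le4$. There is a function $g=g_R$, bounded in $C^2$ uniformly in $R$, such that
\[
\la(t)=R^pg(t/R^4)+O_+(R^p)\qquad\text{for }-cR^4\le t<0 .
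\]
The exponent $\delta$ is uniform for $p$ in compact subsets of $(2,4]$.
\end{lemma}

\begin{proof}
Let $I^{1/2}$ denote convolution with $(\pi t)_+^{-1/2}$. Its inverse is
\[
D^{1/2}m(t)=\frac1{2\sqrt\pi}\int_0^\infty\frac{m(t)-m(t-s)}{s^{3/2}}\,ds .
\]
Put $\ell(t)=R^{-p}\la_R(R^4t)$, $\nu=R^{p-2}$, $\e=R^\delta$, $b=\sqrt\pi\kappa|B|$ and $4c=10^{-4}$. Dividing \eqref{Abel1} by $R^{p+2}$ gives
\[
\nu\ell^2+bI^{1/2}\ell=S_1+F_1+O(\e\nu)\qquad\text{on }[-4c,0).
\]
Here all derivatives of $S_1$ are bounded, and $\|F_1\|_{C^{1/2}}\le C\e$. Mollifying $F_1$ at scale $\nu^2$ changes it by $O(\e\nu)$. So we may also assume that $|F_1'|\le C\e/\nu$.

Let $\chi$ be a cutoff with $\chi=0$ for $t\le-4c$ and $\chi=1$ for $t\ge-3c$. Put
\[
m=\chi\,(S_1+F_1-bI^{1/2}\ell)=\chi\nu\ell^2+O(\e\nu).
\]
Then on $[-2c,0)$ the distribution $D^{1/2}m$ is a continuous function, and
\begin{equation}\label{frac}
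D^{1/2}m+b\ell=bg+O(\e|\log\nu|),\qquad bg:=D^{1/2}\big(\chi S_1+b(1-\chi)I^{1/2}\ell\big).
\end{equation}
The function $g$ is bounded in $C^2([-2c,0))$. We extend it from this interval to $\mathbb R$, with bounded $C^2$ norm. Put $\e_1=\e|\log\nu|+\nu^{1/2}$. Test \eqref{frac} against a bump of mass one and width $\nu$. Since $|m|\le C\nu$ and $\ell\ge0$, we obtain $g\ge-C\e_1$ on $[-2c,0)$.

Let $\chi_1\ge0$ be smooth, with $\chi_1=1$ for $t\le-3c/2$ and $\chi_1=0$ for $t\ge-c$. Put
\[
\Delta=\pm(m-\nu g^2)-K\nu\chi_1,
\]
with $K$ so large that $\Delta\le-\nu$ for $t\le-3c/2$. Fix $t_0<0$, and suppose that $\sup_{t\le t_0}\Delta>0$. Then $D^{1/2}\Delta\ge0$ at some maximum point, as one sees by mollifying and passing to the limit. There $\pm D^{1/2}m\ge-C\nu$, so \eqref{frac} gives $\pm(\ell-g)\le C\e_1$. It follows that $\pm(\ell^2-g^2)\le C\e_1$ at that point, and so $\sup\Delta\le C\nu\e_1$.

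Thus $|\ell^2-g^2|\le C\e_1$ on $[-c,0)$. Since $\ell\ge0$ and $g\ge-C\e_1$, we conclude that $|\ell-g|\le C\sqrt{\e_1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Part 3 is Lemma \ref{abel}. Part 2 follows from Lemma \ref{dich} and \eqref{kappa}. Indeed, the original wall shear is $\beta^{2/3}\la$, while $|t|\sim\beta_*^{1/3}(X^*-x)$ and $B=\beta_*^{-1/3}B_*$.

Let $B<0$. By Lemma \ref{dich}, $\la\le C|t|^{q/4}$ for some $q>2$. Apply Lemma \ref{improve} with this $q$ and with $p<2$ close to $2$. The gain is uniform, so $\cH_p$ holds for some $p>2$.

Whenever $\cH_p$ holds with $2<p<4$, Lemma \ref{smooth} and $\la\to0$ give
\[
\la(t)\le CR^p(R^\delta+|t|/R^4).
\]
Choosing $|t|=R^{4+\delta}$, we obtain $\la\le C|t|^{q/4}$ with $q=4(p+\delta)/(4+\delta)>p$. By Lemma \ref{improve} and iteration, $\cH_p$ holds for all $p<4$. This gives the claim about $u(X^*,y)$.

Finally, let $\delta$ be admissible in Lemma \ref{smooth} for all $p\in[3,4]$, and take $p=4-\delta/4$. On $[-h,0)$, with $h=R^{4+\delta/2}$, the function $\la$ lies within $CR^{4+3\delta/4}$ of an affine function. Since $\la>0$ and $\la\to0$, this proves \eqref{hot}. \qed

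\section{Heated and cooled walls}

We now return to the flows of Section 3.

\begin{theorem}\label{walls}
Consider data in $\cK$ and a solution from Proposition \ref{exist}.
\begin{itemize}
\item[1.] If $T_\infty<1$ and $X^*<x_0$, then $\pa_yT(X^*,0)<0$, and \eqref{hot} holds.
\item[2.] If $T_\infty>1$ and $X^*$ is a wall separation point, then $\pa_yT(X^*,0)>0$, so Theorem \ref{main}(2) applies.
\item[3.] In the setting of Theorem \ref{sep}(2), suppose that $\bar u$ obeys Goldstein's law \eqref{Gold} at $\bar X$. Then \eqref{cold} holds for all small $\e>0$.
\end{itemize}
\end{theorem}

By \cite[Theorem 1]{DM} there are Oleinik solutions with $p'=1$ and increasing data that obey \eqref{Gold}. So part 3 disproves Stewartson's conjecture for cooled walls.

The sign of the heat flux comes from a version of Hopf's lemma at the separation point.

\begin{lemma}\label{hopf}
At a wall separation point, if $\pm\theta>0$ for $\eta>0$, then $\pm B>0$.
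\end{lemma}

\begin{proof}
Let $V=\eta^{2/3}-(\eta^2+|t|)^{3/8}$. Where $V>0$ we have $|t|<\eta^{16/9}$. By \eqref{flat} with $q=\frac32$, in that set $\tau^2/\eta\to2$ as $\eta\to0$. Hence
\[
LV=\big(-\tfrac29+o(1)\big)\eta^{-1/3}<0\qquad\text{in }\{V>0,\ \eta\le\eta_2\},
\]
for a small $\eta_2$. Near the line $\eta=\eta_2$ the operator $L$ is uniformly parabolic up to $t=0$. So Harnack's inequality gives $\pm\theta\ge c$ on this line. By comparison, $\pm\theta\ge cV$, and therefore $\pm\theta\ge cY^{4/3}$ at $t=0$. On the other hand, $\cH_{3/2}$ gives $\theta=BY+O(Y^{3/2})$ at $t=0$. Thus $\pm B>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{walls}]
By the strong maximum principle, $\theta$ has the sign of $T_\infty-1$ for $x,y>0$. Parts 1 and 2 now follow from Theorem \ref{sep}, Lemma \ref{hopf} and Theorem \ref{main}.

In part 3, Theorem \ref{sep} and Lemma \ref{hopf} give $0<B\le\sqrt\e$. Since $x_1,\eta_0,A$ are independent of $\e$, so are $t_1$, the constants in the remainder in \eqref{a}, and the bound $a\le Ce^{\xi/4}$. For fixed $\xi$, Theorem \ref{sep} shows that $a(\xi)$ tends, as $\e\to0$, to the corresponding quantity $\bar a(\xi)$ for $\bar u$. By \eqref{a},
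\[
\liminf_{\e\to0}a_0\ge\bar a(\xi)^2-Ce^{-\delta\xi}.
\]
By \eqref{Gold}, the right side is positive for large $\xi$. So $a_0>0$ for small $\e$, and $a_0+\frac12\kappa BJ(\infty)$ cannot vanish. By Lemma \ref{dich}, $J(\infty)=\infty$ and \eqref{cold} holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B1} J. Buckmaster, \emph{The behaviour of a laminar compressible boundary layer on a cold wall near a point of zero skin friction}, J. Fluid Mech. 44 (1970), 237--247.

\bibitem{B2} J. Buckmaster, \emph{Separation and the compressible boundary layer}, J. Engrg. Math. 5 (1971), 71--80.

\bibitem{CR} C. B. Cohen and E. Reshotko, \emph{Similar solutions for the compressible laminar boundary layer with heat transfer and pressure gradient}, NACA Technical Note 3325, 1955.

\bibitem{DM} A.-L. Dalibard and N. Masmoudi, \emph{Separation for the stationary Prandtl equation}, Publ. Math. Inst. Hautes \'Etudes Sci. 130 (2019), 187--297.

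\bibitem{DW} T. Davies and G. Walker, \emph{On solutions of the compressible laminar boundary-layer equations and their behaviour near separation}, J. Fluid Mech. 80 (1977), 279--292.

\bibitem{DGIM} K. G. Duong, T.-E. Ghoul, S. Iyer and Y. Maekawa, \emph{Boundary-layer separation beyond the square-root law}, arXiv:2610.01689.

\bibitem{E} W. E, \emph{Boundary layer theory and the zero-viscosity limit of the Navier--Stokes equation}, Acta Math. Sin. (Engl. Ser.) 16 (2000), 207--218.

\bibitem{G} S. Goldstein, \emph{On laminar boundary-layer flow near a position of separation}, Quart. J. Mech. Appl. Math. 1 (1948), 43--69.

\bibitem{GW} Y. Guo and Y. Wang, \emph{Steady Prandtl layer for compressible fluids}, arXiv:2509.13988.

\bibitem{HW} R. Hunt and G. Wilks, \emph{On the behaviour of the laminar boundary-layer equations of mixed convection near a point of zero skin friction}, J. Fluid Mech. 101 (1980), 377--391.

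\bibitem{L} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{M} J. H. Merkin, \emph{The effect of buoyancy forces on the boundary-layer flow over a semi-infinite vertical flat plate in a uniform free stream}, J. Fluid Mech. 35 (1969), 439--450.

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{SWZ} W. Shen, Y. Wang and Z. Zhang, \emph{Boundary layer separation and local behavior for the steady Prandtl equation}, Adv. Math. 389 (2021), 107896. Theorem numbers refer to arXiv:1904.08055.

\bibitem{S49} K. Stewartson, \emph{Correlated incompressible and compressible boundary layers}, Proc. Roy. Soc. London Ser. A 200 (1949), 84--100.

\bibitem{S62} K. Stewartson, \emph{The behaviour of a laminar compressible boundary layer near a point of zero skin-friction}, J. Fluid Mech. 12 (1962), 117--128.

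\bibitem{SSK} K. Stewartson, F. T. Smith and K. Kaups, \emph{Marginal separation}, Stud. Appl. Math. 67 (1982), 45--61.

\end{thebibliography}

\end{document}
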